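\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Cp}{{\mathbb C_p}}
\newcommand{\X}{\mathfrak X}
\newcommand{\calo}{\mathcal O}
\newcommand{\calh}{\mathcal H}
\newcommand{\Xd}{X^{\rm div}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\MA}{\operatorname{MA}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1: }}
\newcommand{\eop}{\ $\blacksquare$\medskip}

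\begin{document}

\begin{center}
{\LARGE\bf Existence of projective reduction for $p$-adic surfaces with even first Betti number}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
A proper rigid analytic space has projective reduction if one of its formal models has projective special fibre. This condition has been proposed as a $p$-adic counterpart of the K\"ahler condition. A compact complex surface is K\"ahler exactly when its first Betti number is even. We prove the $p$-adic version of this theorem: a smooth proper rigid surface over a finite extension of $\Q_p$ has projective reduction if and only if its first $\ell$-adic Betti number is even. Semistable reduction is not assumed. In particular, every rigid K3 surface has projective reduction, and for surfaces this property is invariant under deformation.
\end{abstract}

\tableofcontents

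\section{Introduction}

\subsection{Projective reduction: definition and examples}

Smooth proper rigid spaces are the $p$-adic counterparts of compact complex manifolds. Many of them are not algebraic, and some have the same pathologies as non-K\"ahler manifolds. It is natural to look for a condition which excludes these pathologies, and for a way to verify it.

Throughout, $K$ is a finite extension of $\Q_p$ and $\ell\neq p$ is a prime. For a smooth proper rigid space $X$ over $K$ we put $b_1(X)=\dim H^1(X_\Cp,\Q_\ell)$.

\begin{definition}(Li, \cite{Li})
A proper rigid space over $K$ has {\bf projective reduction} if it has a formal model over $\calo_K$ with projective special fibre.
\end{definition}

\begin{example}
Projective varieties have projective reduction. Hopf surfaces do not \cite{Li}.
\end{example}

\begin{theorem}(Li, Hansen--Li, \cite{Li,HaLi})\label{LHL}
If $X$ is smooth and proper with projective reduction, then its Picard variety is proper and $h^{1,0}(X)=h^{0,1}(X)$.
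\end{theorem}

\begin{remark}
This theorem suggested that projective reduction is a $p$-adic K\"ahler condition \cite{HaLi,Sch18}. A related notion of K\"ahler structure, due to Kontsevich and Tschinkel, is developed in \cite{Yu}. Hodge symmetry in higher degrees holds in some cases \cite{Ach}, but fails in general \cite{Pet}. Formality is discussed in \cite{PZ}, and non-algebraic rigid surfaces were studied by Ueno \cite{Ueno}.
\end{remark}

\subsection{Main result: a $p$-adic K\"ahler criterion for surfaces}

The results of Li and Hansen--Li derive cohomological consequences from projective reduction. Over the complex numbers, there is a converse in dimension two.

\begin{theorem}(Kodaira, Miyaoka, Siu; Buchdahl, Lamari, \cite{Siu83,Buc,Lam})
A compact complex surface with even $b_1$ admits a K\"ahler metric.
\end{theorem}

To our knowledge, no $p$-adic analogue was known, even for K3 surfaces. We prove it in general.

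\begin{theorem}\label{main}
Let $X$ be a smooth, proper, geometrically connected rigid surface over $K$. Then $X$ has projective reduction if and only if $b_1(X)$ is even.
\end{theorem}

\pf Subsection \ref{end}.\eop

\begin{corollary}\label{cor}
Let $X$ be as in Theorem \ref{main}.
\begin{description}
\item[(i)] If $H^1(X,\calo_X)=0$, then $X$ has projective reduction. In particular, this holds for all rigid K3 surfaces.
\item[(ii)] In a smooth proper family of such surfaces over a connected rigid space, if one classical fibre has projective reduction, then all classical fibres do.
\item[(iii)] Assume that $X$ has a strictly semistable model after a finite extension of $K$. Then projective reduction, properness of the Picard variety, and the equality $h^{1,0}=h^{0,1}$ are equivalent.
\end{description}
\end{corollary}

\pf Subsection \ref{end}.\eop

\begin{remark}
Part (iii) is a converse to Theorem \ref{LHL}. Its hypothesis conjecturally always holds, and it serves only to compare $b_1$ with the Picard variety. Theorem \ref{main} and parts (i) and (ii) do not use it.
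\end{remark}

\subsection{Hahn--Banach duality and the scheme of the proof}

We follow the plan of Lamari \cite{Lam}, which rests on the duality of Harvey and Lawson \cite{HL}. The role of a $(1,1)$-form is played by a collection of numerical classes, one on each component of the special fibre of a model.

\step1 Gauduchon metrics exist on every model with normal crossings, and they give a Hodge index theorem (Section \ref{sG}). This is analogous to \cite{Gau,Buc}.

\step2 A Gauduchon metric defines a degree map on the cohomology of the dual complex. It vanishes exactly when $b_1$ is even, and in that case there is a closed class of positive square (Section \ref{sD}). The use of a degree map, with its kernel computed by the Hodge--Riemann relations, is taken from Grantcharov, Lejmi and Verbitsky \cite[Section 6]{GLV}.

\step3 The Hahn--Banach theorem, applied on all models, produces a K\"ahler current in this class (Section \ref{sC}).

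\step4 The current is regularized (Sections \ref{sA} and \ref{sR}).

\smallskip
The last step is the hardest one. Non-archimedean regularization theorems on projective varieties use multiplier ideals \cite{BFJ} or test ideals \cite{FGK}; see \cite{Wu} for a recent local theory. Our surface is not algebraic, and our current is only known to satisfy numerical inequalities. We first produce analytic functions from these inequalities, using the orthogonality property of psh envelopes \cite{BGM,BJ}. Then we extract roots of these functions by Scholze's approximation lemma \cite{Sch12}, in the way one would use Frobenius in characteristic $p$. This replaces the Ohsawa--Takegoshi theorem in Demailly's method \cite{Dem}, and gives an analogue of Siu's theorem on Lelong numbers \cite{Siu74}. The local regularizations are glued as in B\l ocki--Ko\l odziej \cite{BK}.

\section{Formal models: basic notions}

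Let $F$ be a finite extension of the completed maximal unramified extension of $K$. By Grothendieck's monodromy theorem, we can choose $F$ so that its absolute Galois group acts unipotently on $H^1(X_\Cp,\Q_\ell)$. We also arrange that $X(F)\ne\emptyset$. The residue field of $F$ is $k=\overline{\mathbb F}_p$. We fix a uniformizer $\pi$ and normalize the absolute value by $\log|\pi|=-1$.

Until Subsection \ref{end}, we write $X$ for the Berkovich space $X_F$. It is compact, connected and has no boundary, and all its models have proper special fibre. See \cite{Ber} for Berkovich spaces.

\subsection{Models with normal crossings}

\begin{definition}
A model $\X$ of $X$ over $\calo_F$ is an {\bf snc model} if it is regular and its special fibre $Y=\sum m_iY_i$ has strict normal crossings support. The multiplicities $m_i$ are arbitrary.
\end{definition}

The components $Y_i$ are smooth proper surfaces, hence projective. The {\bf dual complex} $\Delta$ has a vertex for each $Y_i$, an edge for each irreducible double curve, and a triangle for each triple point. It is connected.

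\begin{proposition}
Every model of $X$ is dominated by an snc model.
\end{proposition}

\pf {\bf Step 1:} The rings of affine open subsets of a model are excellent \cite{Val}. After normalization, the singular locus has dimension at most one. At the generic point of each of its curves, the local ring is resolved by blowing up an ideal primary to the maximal ideal \cite{Lip}. Extend these ideals to an open ideal and blow it up.

The singular locus now lies over finitely many closed points of the normal model. Around each of them choose an affine open set $\operatorname{Spf}A$ containing none of the others. Over it, our blow-up is the completion of a three-dimensional scheme projective over $A$. By \cite[Theorem 1.1]{CP}, this scheme has a proper resolution which is an isomorphism over its regular locus. The completions of these resolutions glue with the rest of the model, giving a regular model.

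\step2 Cover this regular model by affine open sets $\mathfrak U_1,\dots,\mathfrak U_s$. Suppose that some blow-up of it is regular, and is snc over $\mathfrak U=\mathfrak U_1\cup\dots\cup\mathfrak U_{j-1}$. Over $\mathfrak U_j$ it is the completion of an excellent scheme. There the special fibre can be made snc by successively blowing up points and regular curves in it \cite{CJS}.

We perform these blow-ups globally. Before blowing up the closure of a curve, we blow up points not lying over $\mathfrak U_j$, until this closure is regular and has normal crossings with the special fibre over $\mathfrak U\setminus\mathfrak U_j$. These operations preserve regularity everywhere, and the snc property over $\mathfrak U\setminus\mathfrak U_j$. Induction on $j$ finishes the proof.\eop

\subsection{Model functions and $(1,1)$-forms}

A point $x$ of $X$ or $X_\Cp$ is {\bf divisorial} if the residue field of $\calh(x)$ has transcendence degree two over $k$. Each component $Y_i$ of an snc model defines a divisorial point $x_i$, called a {\bf vertex} of the model. Every divisorial point of $X$ arises in this way. The set $\Xd$ of these points is countable, since a model has only countably many open ideals. Functions on $\Xd$ are tacitly pulled back to the divisorial points of $X_\Cp$.

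For a divisorial point $x$, let $N_x=\varinjlim N^1(S)_\R$, where $S$ runs over the smooth projective surfaces whose function field is the residue field of $\calh(x)$.

\begin{definition}
A {\bf form} is a family $\eta=(\eta_x)$ with $\eta_x\in N_x$, indexed by divisorial points. We write $\eta\geq0$ on a set $U$ if $\eta_x$ is nef for all divisorial $x\in U$.
\end{definition}

A line bundle on the special fibre of a model defines a form by pull-back. In particular, a line bundle with a model metric has a curvature form $c_1$. A vertical $\Q$-Cartier divisor $D$ on a model defines a continuous function $\phi$, called a {\bf model function}, and we put $dd^c\phi=c_1(\calo(D))$. On an snc model, $D=\sum m_i\phi(x_i)Y_i$. On a fixed snc model we also allow real coefficients in this formula.

We use the following standard facts, over $F$ and over $\Cp$; see \cite[Sections 2 and 3]{GM}.
\begin{itemize}
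\item Being a model function is a local property, and it is stable under maxima and minima. A model function on an affinoid domain extends to the whole space. Every line bundle has a model metric.
\item The curvature at $x$ depends only on the germ of the metric at $x$. If $e$ is a local frame, then $c_1=dd^c(-\log\|e\|)$.
\item If analytic functions $f_j$ have no common zero, then $dd^c\log\max|f_j|\geq0$.
\item If $\eta+dd^c\phi_j\geq0$ for $j=1,2$, then $\eta+dd^c\max(\phi_1,\phi_2)\geq0$.
\end{itemize}
The last fact holds for any form $\eta$. Indeed, if $\phi_1(x)=\phi_2(x)$, then the two functions $\max(\phi_1,\phi_2)-\phi_j$ induce effective divisors without a common component on a suitable surface $S$.

\section{Gauduchon metrics on a formal model}\label{sG}

Throughout this section, $\X$ is an snc model.

\subsection{Closed classes and boundaries}

A {\bf class} on $\X$ is a collection $\alpha=(\alpha_i)$ with $\alpha_i\in N^1(Y_i)_\R$. The space of classes carries the non-degenerate pairing
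\[
\langle\alpha,\beta\rangle=\sum_i m_i\,\alpha_i\cdot\beta_i .
\]
A class is {\bf closed} if $\alpha_i\cdot C=\alpha_j\cdot C$ for each double curve $C\subset Y_i\cap Y_j$.

Let $a$ be a real $1$-cochain on $\Delta$. We write $a_{ij}(C)=-a_{ji}(C)$ for its value on the edge $C$, oriented from $i$ to $j$. Define a class $T(a)$ by
\[
T(a)_i=\sum_{j\neq i}\ \sum_{C\subset Y_i\cap Y_j}m_j\,a_{ij}(C)\,C .
\]
These classes play the role of $(1,1)$-parts of boundaries. Summing over edges, we get
\[
\langle T(a),\alpha\rangle=\sum_C m_im_j\,a_{ij}(C)\,(\alpha_i\cdot C-\alpha_j\cdot C).
\]
Thus the closed classes form the orthogonal complement of the image of $T$.

For a function $\phi$ on the vertices, put $(\delta\phi)_{ij}=\phi_j-\phi_i$. Since $Y$ is a principal divisor, $dd^c\phi=T(\delta\phi)$. This class is closed.

\begin{lemma}\label{triple}
For every cochain $a$,
\[
\langle T(a),T(a)\rangle=-\sum_P m_im_jm_l\,(a_{ij}+a_{jl}+a_{li})^2 ,
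\]
where the sum is over the triple points $P\in Y_i\cap Y_j\cap Y_l$.
\end{lemma}

\pf For a double curve $C\subset Y_i\cap Y_j$, the equality $Y\cdot C=0$ is the triple point formula
\[
m_j(C^2)_{Y_i}+m_i(C^2)_{Y_j}=-\sum_{P\in C}m_l .
\]
Hence the self-intersections of $C$ contribute $-a_{ij}^2\sum_{P\in C}m_im_jm_l$. The intersections of distinct double curves at $P$ contribute
\[
2m_im_jm_l\,(a_{ij}a_{il}+a_{ji}a_{jl}+a_{li}a_{lj}).
\]
Adding these terms gives the formula.\eop

\subsection{Gauduchon metrics and the Hodge index theorem}

\begin{definition}
A {\bf Hermitian metric} on $\X$ is a class whose components are all ample. A class $\alpha$ is {\bf Gauduchon} if $\langle\alpha,dd^c\phi\rangle=0$ for all functions $\phi$ on the vertices. We denote by $G(\X)$ the space of Gauduchon classes modulo the image of $dd^c$.
\end{definition}

Closed classes and the classes $T(a)$ are Gauduchon, and the pairing descends to $G(\X)$.

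\begin{lemma}\label{gaud}
\begin{description}
\item[(i)] If all components of $dd^c\phi$ are pseudoeffective, then $\phi$ is constant.
\item[(ii)] There is a Gauduchon Hermitian metric $\omega$ on $\X$.
\item[(iii)] For any such $\omega$ and any class $\alpha$ with $\langle\alpha,\omega\rangle=0$, there is a function $\phi$ such that $(\alpha+dd^c\phi)_i\cdot\omega_i=0$ for all $i$.
\end{description}
\end{lemma}

\pf For a Hermitian metric $h$, consider the operator
\[
(D\phi)_i=m_i\,h_i\cdot(dd^c\phi)_i=\sum_jw_{ij}(\phi_j-\phi_i).
\]
Here $w_{ij}=m_im_j\,h_i\cdot(Y_i\cap Y_j)$ is positive for adjacent vertices. By the maximum principle, $D\phi\geq0$ forces $\phi$ to be constant. This proves (i).

It also shows that the image of $D$ is a hyperplane containing no non-zero vector with non-negative entries. Hence it is annihilated by a vector $(c_i)$ with positive entries, and $\omega=(c_ih_i)$ is Gauduchon. For $h=\omega$, the image of $D$ is the hyperplane of vectors with sum zero. This gives (iii).\eop

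\begin{theorem}\label{index}
Let $\omega$ be a Gauduchon metric. Then $\langle\omega,\omega\rangle>0$, and the pairing is negative definite on $\omega^\perp\subset G(\X)$.
\end{theorem}

\pf By Lemma \ref{gaud}, an element of $\omega^\perp$ has a representative with $\alpha_i\cdot\omega_i=0$ for all $i$. Apply the Hodge index theorem on each $Y_i$.\eop

\section{The degree map and the first Betti number}\label{sD}

Let $\X$ be an snc model with a Gauduchon metric $\omega$.

\begin{definition}
The {\bf degree map} $\deg:H^1(\Delta,\R)\to\R$ sends the class of a cocycle $a$ to $\langle T(a),\omega\rangle$. We denote its rank by $\epsilon\in\{0,1\}$, and the space of cocycles with $T(a)=0$ by $\mathcal P$.
\end{definition}

\begin{theorem}\label{degree}
The sequence
\[
0\longrightarrow\mathcal P\longrightarrow H^1(\Delta,\R)\stackrel{\deg}\longrightarrow\R
\]
is exact. Moreover, $\epsilon=0$ if and only if there is a closed class $L$ with $\langle L,L\rangle>0$.
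\end{theorem}

\pf {\bf Step 1:} The first map is injective by Lemma \ref{gaud} (i). For a cocycle $a$, the class $T(a)$ has square zero by Lemma \ref{triple}. If $\deg a=0$, then Theorem \ref{index} gives $T(a)=dd^c\phi$, so $a-\delta\phi\in\mathcal P$. This proves exactness.

\step2 Let $B\subset G(\X)$ be the image of $T$. By Lemma \ref{triple} it is negative semidefinite, and its vectors of square zero come from cocycles. If $\epsilon=0$, these vectors vanish by Step 1, so $B$ is negative definite. Then $B^\perp$ contains a vector of positive square, and any class representing it is closed.

Conversely, if $L$ is closed with positive square, then $B$ lies in the negative definite space $L^\perp$. Hence $T(a)=0$ in $G(\X)$ for all cocycles $a$, and $\epsilon=0$.\eop

\begin{theorem}\label{betti}
We have $b_1(X)\equiv\epsilon\pmod 2$.
\end{theorem}

\pf {\bf Step 1:} Let $F_\infty$ be obtained from $F$ by adjoining compatible $\ell$-power roots of $\pi$, and let $\gamma$ be a topological generator of its Galois group. The unipotent Galois action on $H^1$ factors through this group, and the absolute Galois group of $F_\infty$ has order prime to $\ell$. Hence
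\[
H^1(X_\Cp,\Q_\ell(1))=H^1(X_{F_\infty},\Q_\ell(1)).
\]

Let $R^q$ be the nearby cycle sheaves of $X_{F_\infty}$ on $Y$, with coefficients in $\mu_{\ell^n}$. Their stalks are computed on the strict henselizations of $\X$ \cite[Theorem 3.5.13]{Hub}. For $q\leq1$ they are given by Abhyankar's lemma; compare \cite[Expos\'e I, 3.3]{SGA7}. Take a point lying on the components $Y_i$, $i\in I$, and let $d$ be the $\ell$-part of $\gcd_{i\in I}m_i$. Then the stalks of $R^0$ and $R^1$ are sums of $d$ copies of
\[
\mu_{\ell^n}\qquad\text{and}\qquad\big(\Z^I/\Z\cdot(m_i/d)_{i\in I}\big)\otimes\Z/\ell^n
\]
respectively, and $\gamma$ permutes the copies cyclically.

\step2 On the \'etale site of $Y$ there is an exact sequence
\[
0\to\calo_\X^*\to\calo_\X[1/\pi]^*/\pi^\Z\to\mathcal D\to0,\qquad
\mathcal D=\Big(\bigoplus\Z_{Y_i}\Big)\big/\,\Z\cdot(m_i).
\]
The group $\pi^{\Z[1/\ell]}\subset F_\infty^*$ is uniquely $\ell$-divisible. Therefore Kummer theory maps the two-term complex given by multiplication by $\ell^n$ on the middle sheaf to the nearby cycle complex. By Step 1, this identifies $\mu_{\ell^n}$ and $\mathcal D/\ell^n$ with the $\gamma$-invariants of $R^0$ and $R^1$, up to groups of exponent bounded independently of $n$.

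Pass to $\Q_\ell$-coefficients, and take the $\gamma$-unipotent part of the Leray spectral sequence. We obtain an exact sequence
\[
0\to H^1(Y,\Q_\ell(1))\to H^1(X_\Cp,\Q_\ell(1))\to H^0(Y,\mathcal D)\otimes\Q_\ell\to H^2(Y,\Q_\ell(1)).
\]
Up to sign, the last arrow is the boundary map $H^0(Y,\mathcal D)\to\Pic(\X)$ followed by the first Chern class.

\step3 A section of $\mathcal D\otimes\Q$ is locally a vertical divisor $\sum m_i\phi_iY_i$, with $\phi$ defined up to a constant. Thus it is a rational cocycle $a$ on $\Delta$. The associated $\Q$-line bundle has class $T(a)$.

A numerically trivial line bundle on a proper scheme over $\overline{\mathbb F}_p$ is torsion, and $N^1(Y_i)_{\Q_\ell}$ embeds in $H^2(Y_i,\Q_\ell(1))$. So the kernel of the last arrow has dimension $\dim\mathcal P=b_1(\Delta)-\epsilon$.

The Mayer--Vietoris spectral sequence of $Y$ degenerates at $E_2$ by weights. It gives
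\[
b_1(Y)=b_1(\Delta)+\dim\ker\Big(\bigoplus H^1(Y_i,\Q_\ell)\to\bigoplus H^1(C,\Q_\ell)\Big).
\]
This kernel comes from a homomorphism of Picard varieties, so it has even dimension $2g$. We conclude that $b_1(X)=2b_1(\Delta)+2g-\epsilon$.\eop

\section{Currents on a rigid surface}\label{sC}

Fix an snc model $\X_0$, with special fibre $\sum m_iY_i$.

\subsection{Classes as forms}

Let $\lambda_i$ be the model function of the divisor $m_iY_i$. These functions are non-negative and have sum $1$, and $\lambda_i(x)>0$ exactly when the centre of $x$ lies in $Y_i$. We regard a class $\alpha$ on $\X_0$ as the form
\[
\alpha_x=\sum_i\lambda_i(x)\,\alpha_i ,
\]
where $\alpha_i$ is pulled back to $N_x$. If $\alpha$ is closed, this is the pull-back of $\alpha_i$ for any $i$ with $\lambda_i(x)>0$.

\begin{lemma}\label{pot}
Let $L$ be a closed class and $H$ a Hermitian metric on $\X_0$.
\begin{description}
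\item[(i)] For each $x\in X$ there is a model function $\rho$ such that
\[
L-H\leq dd^c\rho\leq L-\tfrac12H
\]
in a neighbourhood of $x$.
\item[(ii)] For any finite family of model functions $\chi_\alpha$, there are a model function $\kappa$ and a number $A$ such that $dd^c(\chi_\alpha+\kappa)\geq-AH$ for all $\alpha$.
\end{description}
\end{lemma}

\pf {\bf (i)} Let $W$ be the closure of the centre of $x$. The class $H^x=\sum\lambda_i(x)H_i|_W$ is ample on $W$. Choose a rational class $\eta$ on $W$ close to $L|_W-\frac34H^x$. Points near $x$ have centre in $W$, and the $\lambda_i$ are continuous. So the pull-back of $\eta$ lies between $L-H$ and $L-\frac12H$ near $x$.

It remains to find a potential for $\eta$. By linearity we may assume that $\eta=-E$, with $E$ an effective Cartier divisor on $W$. Let $\mathfrak i_W\subset\mathfrak i_E$ be the ideals of $W$ and $E$ in $\X_0$. The open set $U=\{|\mathfrak i_W|<|\mathfrak i_E|\}$ contains $x$. On the blow-up of $\mathfrak i_E$, its points have centre in the closed set where the map $\mathfrak i_W\to\calo(1)$ vanishes. On this set, $\calo(1)$ is a quotient of the pull-back of $\mathfrak i_E/\mathfrak i_W=\calo_W(-E)$, hence is equal to it. Therefore $dd^c\log|\mathfrak i_E|=-E$ on $U$.

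{\bf (ii)} Choose a blow-up of $\X_0$ on which all the $\chi_\alpha$ are defined. Let $\kappa$ be given by a large multiple of a relatively ample vertical divisor. For large $A$, the class $dd^c(\chi_\alpha+\kappa)+\frac A3H_i$ is ample on the preimage of $Y_i$. At every point, some $\lambda_i$ is at least $\frac13$.\eop

\subsection{Existence of K\"ahler currents}

Let $\mu:\X\to\X_0$ be a morphism of snc models. Evaluating the form $\alpha$ at the vertices of $\X$ gives a class $\mu^*\alpha$ on $\X$. For a function $\Phi$ defined at the vertices of $\X$, let $\Phi_\X$ be the real model function on $\X$ with the same values at these vertices.

\begin{definition}
Let $\theta$ be a class on $\X_0$. A {\bf $\theta$-potential on $\X$} is a real model function $\phi$ on $\X$ such that all components of $\mu^*\theta+dd^c\phi$ are pseudoeffective. A function $\Phi:\Xd\to\R$ is {\bf $\theta$-psh} if $\Phi_\X$ is a $\theta$-potential on every snc model $\X$ dominating $\X_0$.
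\end{definition}

\begin{lemma}\label{mean}
Let $\X'\to\X\to\X_0$ be morphisms of snc models, and let $\phi$ be a $\theta$-potential on $\X'$. Then $\phi\leq\phi_\X$, and $\phi_\X$ is a $\theta$-potential on $\X$.
\end{lemma}

\pf Suppose that $u=\phi-\phi_\X$ has a positive maximum. Let $\Sigma$ be the set of components of the special fibre of $\X'$ at whose vertices it is attained. They are all exceptional over $\X$. Among their images in $\X$ choose one of maximal dimension, and let $\xi$ be a general closed point of it.

Let $E\in\Sigma$ meet the fibre over $\xi$. If $E$ maps onto a curve, let $\Gamma$ be its fibre over $\xi$. If $E$ maps to $\xi$, let $\Gamma$ be an ample curve on $E$. In both cases $\Gamma$ is nef on $E$, and $\theta+dd^c\phi_\X$ has degree zero on $\Gamma$. Hence $dd^cu\cdot\Gamma\geq0$.

On the other hand, $dd^cu$ is represented on $E$ by the divisor
\[
\sum_{E'\ne E}m_{E'}\big(u(x_{E'})-u(x_E)\big)\,E'\cap E,
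\]
whose coefficients are non-positive. Since $\xi$ is general, each component $E'$ meeting $E$ over $\xi$ has $(E'\cap E)\cdot\Gamma>0$, so it belongs to $\Sigma$. The fibre over $\xi$ is connected, hence all components meeting it belong to $\Sigma$. This is impossible, because one of them is not exceptional.

Thus $\phi_\X-\phi$ is non-negative, and it vanishes at the vertices of $\X$. At these vertices $dd^c(\phi_\X-\phi)$ is effective, which proves the second assertion.\eop

In particular, a $\theta$-psh function satisfies $\Phi\leq\Phi_\X$ for all $\X$. So it is bounded above, and on $\Xd$ it is the pointwise limit of a sequence of model functions lying above it.

\begin{theorem}\label{current}
Assume that $b_1(X)$ is even. Then there are a rational closed class $L$ and a Hermitian metric $H$ on $\X_0$, and an $(L-H)$-psh function $\Phi$.
\end{theorem}

\pf {\bf Step 1:} Let $\omega_0$ be a Gauduchon metric on $\X_0$. By Theorems \ref{degree} and \ref{betti}, there is a closed class $L$ of positive square. We may take it rational, with $\langle L,\omega_0\rangle>0$. Let $H$ be a small positive multiple of $\omega_0$. Then $\theta=L-H$ is Gauduchon, with $\langle\theta,\theta\rangle>0$ and $\langle\theta,\omega_0\rangle>0$.

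\step2 Let $\mu:\X\to\X_0$ be a morphism of snc models. For classes $\alpha,\beta$ on $\X_0$ and a function $\phi$ on the vertices of $\X$, we have
\[
\langle\mu^*\alpha,\mu^*\beta\rangle=\langle\alpha,\beta\rangle,\qquad
\langle\mu^*\alpha,dd^c\phi\rangle=\langle\alpha,dd^c\phi_{\X_0}\rangle .
\]
The first equality holds because exceptional components do not contribute. The second is the projection formula
\[
\sum m_i\,\mu^*\alpha_i\cdot D\cdot\mu^*Y_i=\sum m_i\,\alpha_i\cdot\mu_*D\cdot Y_i,
\]
where $D$ is the divisor of $\phi$. In particular, $\mu^*\theta$ and $\mu^*\omega_0$ are Gauduchon.

Let $\omega$ be a Gauduchon metric on $\X$. The class $\mu^*\omega_0$ is nef and non-zero, so $\langle\mu^*\omega_0,\omega\rangle>0$. By Theorem \ref{index}, the classes $\omega$, $\mu^*\omega_0$ and $\mu^*\theta$ lie in the same component of the cone of vectors of positive square in $G(\X)$.

\step3 Suppose that there is no $\theta$-potential on $\X$. Then the affine space $\mu^*\theta+\operatorname{im}dd^c$ misses the open convex cone of classes with big components. The Hahn--Banach theorem gives a non-zero Gauduchon class $\beta$ with nef components such that $\langle\beta,\mu^*\theta\rangle\leq0$.

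But $\langle\beta,\beta\rangle\geq0$ and $\langle\beta,\omega\rangle>0$. So $\beta$ is a non-zero vector in the closure of the cone from Step 2, and $\langle\beta,\mu^*\theta\rangle>0$. This is a contradiction.

\step4 The $\theta$-potentials on $\X$ vanishing at a fixed vertex of $\X_0$ form a non-empty closed convex set. It contains no ray by Lemma \ref{gaud} (i), so it is compact. By Lemma \ref{mean}, these sets form an inverse system. Take for $\Phi$ any element of the inverse limit.\eop

\section{Approximation of currents by analytic functions}\label{sA}

In this section and the next, $L$, $H$ and $\Phi$ are as in Theorem \ref{current}.

\subsection{Charts and balls}

Let $\mathbb T=\{|z_1|=|z_2|=1\}$ be the two-dimensional affinoid torus.

\begin{definition}
A {\bf chart} is an affinoid domain $V\subset X$ with the following data.
\begin{description}
\item[(i)] A finite \'etale map $z=(z_1,z_2)$ from $V$ to a rational subdomain of $\mathbb T$.
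\item[(ii)] An identification of $V$ with the subset $\{\max|t_i|\leq1\}$ of an affine variety $M^\circ$ with coordinates $t_i$, and a positive integer multiple $\tau$ of $\log\max|t_i|$.
\item[(iii)] A model function $\rho$ on $X$ such that $L-H\leq dd^c\rho\leq L-\frac12H$ on $V$, and $\Phi_\rho:=\Phi+\rho\leq0$ on $\Xd$.
\end{description}
We put $V_s=\{\tau\leq-s\}\subset V$.
\end{definition}

The set $\{\tau<0\}$ lies in the interior of $V$ relative to $F$. Since $X$ has no boundary, it is open in $X$.

\begin{lemma}
Every point $x\in X$ lies in the set $\{\tau<-5\}$ of some chart.
\end{lemma}

\pf Choose \'etale coordinates near $x$, and replace them by $1+\pi^Nz_i$ with $N$ large. An \'etale map is locally finite, so $x$ has arbitrarily small connected affinoid neighbourhoods $V$ satisfying (i). Lemma \ref{pot} gives $\rho$, after subtracting a constant.

By Elkik's theorem \cite[Th\'eor\`eme 7]{Elk}, the ring of power-bounded functions on the smooth affinoid $V$ is the completion of a finitely generated $\calo_F$-algebra. Its generators $t_i$ give (ii). Since $x$ is an interior point, the residues of the $t_i(x)$ lie in $k$. Subtracting constants, we get $|t_i(x)|<1$. It remains to take a large multiple for $\tau$.\eop

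Put $D^\nu=\partial_z^\nu/\nu!$ for $\nu\in\Z_{\geq0}^2$. The derivations $\partial/\partial z_i$ are bounded on $\calo(V)$, so Taylor expansions converge with a uniform radius. Hence there is $r_0\leq|p|$ with the following property. For $y\in V(\Cp)$ and $r\leq r_0$, the point $y$ lies in a unique {\bf ball} $B(y,r)\subset V_\Cp$ which $z$ maps isomorphically onto the closed polydisc of radius $r$ about $z(y)$. Radii are always taken in $|\Cp^*|$.

The Shilov point $y_r$ of this ball is divisorial, and
\begin{equation}\label{taylor}
|f(y_r)|=\sup_{B(y,r)}|f|=\max_\nu r^{|\nu|}|D^\nu f(y)| .
\end{equation}
For $r$ small enough, any given affinoid subdomain is a union of balls of radius $r$, and any given model function is constant on such balls. We shrink $r_0$ so that this applies to $V_1,V_2,V_3$ and $\rho$.

Similarly, for finitely many charts $V^\alpha$ there is a constant $\Lambda>1$ in $|\Cp^*|$ such that
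\begin{equation}\label{balls}
B^\beta(y,r)\subset B^\gamma(y,\Lambda r)
\end{equation}
for all $\Cp$-points $y$ of $V^\beta\cap V^\gamma$ and all small $r$.

\subsection{From numerical positivity to analytic functions}

We need the following result, which is a consequence of the differentiability of non-archimedean volumes.

\begin{theorem}(Orthogonality, \cite[Section 2]{BJ}, \cite{BGM})\label{orth}
Let $\psi$ be a model metric on an ample line bundle over a projective $F$-variety, written additively. Then $\int(\psi-u)\MA(u)\to0$ along the directed set of semipositive model metrics $u<\psi$.
\end{theorem}

Fubini--Study metrics $u=\frac1d\log\max|f_j|$ are cofinal in this directed set. The measure $\MA(u)$ is positive and is determined locally. Its mass at a vertex $x_i$ of an snc model is $m_i(dd^cu)_{x_i}^2$.

\begin{proposition}\label{comp}
Let $V$ be a chart, and let $\psi$ be a model function with $\Phi_\rho\leq\psi\leq0$. For each divisorial point $x\in V_1$ and each $\delta>0$, there are $f\in\calo(V)$ and $d\geq1$ such that
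\[
\tfrac1d\log|f|\leq\psi\ \text{ on }V_1,\qquad\tfrac1d\log|f(x)|\geq\Phi_\rho(x)-\delta .
\]
\end{proposition}

\pf {\bf Step 1:} Let $M$ be the projective closure of $M^\circ$. Put $b=A(\tau+\frac12)$, where $A$ is a positive integer with $A/2\geq-\min\psi$. Define $\tilde\psi=\max(\psi,b)$ on $V$, and $\tilde\psi=b$ elsewhere on $M^\circ$. This is a model metric on a positive multiple of $\calo_M(1)$, and it equals $\psi$ on $V_1$.

The function $\max(b,\min\psi)-A/8$ is a Fubini--Study metric lying strictly below $\tilde\psi$. By Theorem \ref{orth}, there are Fubini--Study metrics $u<\tilde\psi$, lying above this one, for which
\[
I(u)=\int(\tilde\psi-u)\MA(u)
\]
is arbitrarily small. Such a $u$ is positive on $V\cap\{\tau\geq-\frac14\}$. We extend $u|_{V_{1/8}}$ to a model function on $X$ which is non-negative outside $V_{1/4}$, and still denote it by $u$.

\step2 Choose $f_0,f_1,f_2\in\calo(V)$ with the same non-zero absolute value at $x$, such that $f_1/f_0$ and $f_2/f_0$ have algebraically independent residues at $x$. For large $N$, put $w=\log\max(|f_0|,|f_1|,|f_2|,|\pi|^N)$. Then $dd^cw\geq0$ on the interior of $V$, and $(dd^cw)_x^2>0$. Subtract a constant, and extend $w$ to a non-positive model function on $X$.

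\step3 Fix $t>0$. Take an snc model $\X$ dominating $\X_0$, on which $u$, $w$ and $\rho$ are defined and $x$ is a vertex. In this step, indices refer to the components of $\X$. Put
\[
h_i=\max\big((\Phi_\rho+tw-u)(x_i),\,0\big).
\]
If $h_i>0$, then $x_i\in V_{1/4}$. At such a vertex, $(dd^c(\Phi_\X+\rho))_i$ is pseudoeffective, because $dd^c\rho\geq L-H$. The function $h-(\Phi_\X+\rho+tw-u)$ is non-negative and vanishes at $x_i$, so its $dd^c$ is effective there. Therefore
\[
(dd^ch)_i-(t\,dd^cw-dd^cu)_i\quad\text{is pseudoeffective whenever }h_i>0 .
\]
The closed class $\alpha=t\,dd^cw+dd^cu$ is nef at these vertices. Intersect with $m_ih_i\alpha_i$ and sum over $i$:
\begin{align*}
\sum_im_ih_i\big(t^2(dd^cw)_i^2-(dd^cu)_i^2\big)
&\leq\sum_im_ih_i\,\alpha_i\cdot(dd^ch)_i\\
&=-\sum_Cm_im_j(h_i-h_j)^2\,\alpha\cdot C\ \leq\ 0 .
\end{align*}
Since $h_i\leq(\tilde\psi-u)(x_i)$ whenever $h_i>0$, we get $t^2h(x)(dd^cw)_x^2\leq I(u)$. Hence
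\[
u(x)\geq\Phi_\rho(x)+tw(x)-\frac{I(u)}{t^2(dd^cw)_x^2}.
\]
Choose first $t$ and then $I(u)$ small, so that $u(x)\geq\Phi_\rho(x)-\delta$. For $f$ take one of the functions defining $u$ which attains the maximum at $x$.\eop

\subsection{Extraction of roots}

The degree $d$ in Proposition \ref{comp} is not controlled. The next lemma allows us to prescribe it.

\begin{lemma}\label{root}
Let $W=V_{1,\Cp}$, let $f\in\calo(W)$, and let $q$ be a power of $p$. Let $x\in W$ and $0<\eta<\min(1,|f(x)|^{1/q})$. Then there is $h\in\calo(W)$ such that $|h(x)|\geq|f(x)|^{1/q}$ and
\[
|h(y_r)|\leq r^{-4}\max\big(|f(y_r)|^{1/q},\eta\big)\qquad\text{for all }y\in W(\Cp),\ r\leq r_0 .
\]
\end{lemma}

\pf {\bf Step 1:} Let $W_N\to W$ be the cover given by $\zeta_i^{p^N}=z_i$. The completion of $\bigcup\calo(W_N)$ is a perfectoid algebra \cite[Lemma 4.5]{Sch13}. By the approximation lemma \cite[Corollary 6.7]{Sch12}, there is an element $g$ of its tilt such that
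\[
\max(|g^\sharp|,\eta^q)=\max(|f|,\eta^q)
\]
at every point. Approximating $(g^{1/q})^\sharp$ at a finite level, we find $N$ and $\tilde h\in\calo(W_N)$ with $\max(|\tilde h|,\eta)=\max(|f|^{1/q},\eta)$.

Write $\tilde h=\sum h_j\zeta^j$, with $h_j\in\calo(W)$ and $0\leq j_1,j_2<p^N$. One of the coefficients satisfies $|h_j(x)|\geq|f(x)|^{1/q}$. It remains to prove the following claim: if $|\tilde h|\leq c$ on the preimage of $B(y,r)$, then $|h_j|\leq r^{-4}c$ on $B(y,r)$ for all $j$.

\step2 Any $\Cp$-point of a ball is a centre, so it suffices to bound $h_j(y)$. Rescaling the $\zeta_i$, we may assume that $z(y)=(1,1)$. Choose $m$ with $|p|^{m+1}\leq r<|p|^m$. Enlarging $N$ does not change the non-zero coefficients, so we may write $N=m+s$ with $s\geq1$.

We explain the estimate in one variable. Let $\xi^{p^m}=1$ and $\zeta_0^{p^s}=\xi$. The disc $|\zeta-\zeta_0|\leq|p|^{1/p^s}$ maps into $|z-1|\leq|p|^{m+1}$, and it contains all roots of $\zeta^{p^s}-\xi$. The remainder of $\tilde h$ modulo this polynomial is
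\[
\sum_{a<p^s}\Big(\sum_{b<p^m}h_{a+p^sb}(y)\,\xi^b\Big)\zeta^a .
\]
By Weierstrass division, it is bounded by $c$ on the disc. Its degree is less than $p^s$, so its coefficients in powers of $\zeta-\zeta_0$ are bounded by $|p|^{-1}c$. The same bound then holds in powers of $\zeta$. Fourier inversion over the roots of unity $\xi$ gives $|h_j(y)|\leq|p|^{-m-1}c$.

In two variables, we divide and invert in each variable in turn. This gives
\[
|h_j(y)|\leq|p|^{-2m-2}c\leq(|p|r)^{-2}c\leq r^{-4}c,
\]
which proves the claim.\eop

\subsection{A $p$-adic version of Demailly's approximation}

For $n\geq1$, let $\calh_n$ be the set of all $h\in\calo(V_{2,\Cp})$ such that
\begin{equation}\label{Hn}
\log|h(y_r)|\leq n\Phi_\rho(y_r)+5|\log r|\qquad\text{for all }y\in V_2(\Cp),\ r\leq r_0 .
\end{equation}
It is a bounded $\calo_\Cp$-module.

\begin{theorem}\label{approx}
For each divisorial point $x\in V_{2,\Cp}$, there is $h\in\calh_n$ with $\log|h(x)|\geq n\Phi_\rho(x)-2$.
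\end{theorem}

\pf {\bf Step 1:} Choose model functions $\psi_j$ with $\Phi_\rho\leq\psi_j\leq0$, converging pointwise to $\Phi_\rho$ on $\Xd$. Apply Proposition \ref{comp} to $\psi_j$ with $\delta=1/(2n)$, obtaining $f$ and $d$. Choose a fraction $b/q\geq n/d$ close to $n/d$, with $q$ a power of $p$. Apply Lemma \ref{root} to $f^b$, with $\eta$ small. This gives $h_j\in\calo(V_{1,\Cp})$ such that
\[
|h_j(x)|\geq E:=e^{n\Phi_\rho(x)-1},\qquad|h_j(y_r)|\leq r^{-4}e^{n\psi_j(y_r)} .
\]
In particular, the $h_j$ are uniformly bounded.

\step2 Rescale the $t_i$ to coordinates $T_i$ which embed $V_{1,\Cp}$ as a closed subspace of a unit polydisc. Then $h_j=\sum_\nu a_{j,\nu}T^\nu$, with all $|a_{j,\nu}|$ bounded by a constant $c$. The monomials $T^\nu$ tend to zero uniformly on $V_2$. Fix a degree beyond which $2c|T^\nu(x)|<E/2$, and let $P_j$ be the truncation of $h_j$ at this degree. Then $|P_j(x)|\geq E$.

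On the finite-dimensional space of such truncations, there are finitely many linear forms $l$ with
\[
\max|l(P)|\leq|P(x)|\leq2\max|l(P)| .
\]
Passing to a subsequence, we may assume that one of them satisfies $|l(P_j)|\geq E/2$ for all $j$.

\step3 The sequences $a_\nu=(a_{j,\nu})_j$ span a closed subspace of countable type in the space of bounded sequences. We apply the Hahn--Banach theorem for spaces of countable type \cite[Chapter 3]{vR} to the seminorm $\limsup|b_j|$. It gives a linear form $\lambda$ on this subspace with
\[
|\lambda(b)|\leq2\limsup|b_j|,\qquad\big|\lambda\big((l(P_j))_j\big)\big|\geq E/2 .
\]
Put $h=\sum\lambda(a_\nu)T^\nu\in\calo(V_{2,\Cp})$. Its truncation $P$ satisfies $|l(P)|\geq E/2$, so $|h(x)|\geq E/2$. At a $\Cp$-point $y$ we have $h(y)=\lambda((h_j(y))_j)$. Taking the supremum over a ball gives $|h(y_r)|\leq2r^{-4}e^{n\Phi_\rho(y_r)}$. Since $2\leq1/r$, we have $h\in\calh_n$.\eop

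\section{Regularization of K\"ahler currents}\label{sR}

Fix finitely many charts $V^\alpha$ such that the sets $\{\tau_\alpha<-5\}$ cover $X$, and fix $\Lambda$ as in \eqref{balls}. We write $y^\alpha_r$ for the Shilov point of $B^\alpha(y,r)$, and omit $\alpha$ when only one chart is involved.

\subsection{Lelong numbers and Siu's theorem}

\begin{theorem}\label{siu}
For $y\in X(\Cp)$, the limit
\[
\nu(y)=\lim_{r\to0}\frac{\Phi(y_r)}{\log r}
\]
exists and does not depend on the chart with $y\in V_2$. For each $c>0$, the set $E_c=\{\nu\geq c\}$ is a closed analytic subset of $X_\Cp$ of dimension at most one.
\end{theorem}

\pf Let $o_n(y)$ be the minimal order of vanishing at $y$ of the elements of $\calh_n$. Since $\calh_n$ is bounded, \eqref{taylor} gives
\[
\sup_{h\in\calh_n}\log|h(y_r)|=o_n(y)\log r+O(1)\qquad\text{as }r\to0 .
\]
By \eqref{Hn} and Theorem \ref{approx}, the lower and upper limits of $\Phi(y_r)/\log r$ lie between $o_n(y)/n$ and $(o_n(y)+5)/n$. So the limit exists, and
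\begin{equation}\label{orders}
n\nu(y)-5\leq o_n(y)\leq n\nu(y).
\end{equation}

By \eqref{balls}, we have $|h(y^\beta_r)|\leq|h(y^\gamma_{\Lambda r})|$ for the functions $h\in\calh_n$ of the chart $V^\gamma$. Apply Theorem \ref{approx} at $y_r^\beta$ and \eqref{Hn} at $y^\gamma_{\Lambda r}$, and let $n\to\infty$. We get $\Phi(y_r^\beta)\leq\Phi(y^\gamma_{\Lambda r})$, so $\nu$ does not depend on the chart.

Finally, \eqref{orders} gives $E_c=\bigcap_n\{o_n\geq nc-5\}$ in $V_2$. This set is analytic. It is nowhere dense, because $\calh_n$ does not vanish identically on any component.\eop

\subsection{Removing the divisorial part}

Fix $c>0$. Let $Z_j$ be the finitely many irreducible curves in $E_c$, and put $\nu_j=\inf_{Z_j}\nu$. Choose rational numbers $a_j\in(\nu_j-c/2,\nu_j)$, and put $Z=\sum a_jZ_j$. The set
\[
S=\{y\in X(\Cp):\ \nu(y)-\operatorname{mult}_yZ\geq c\}
\]
is finite. Indeed, $E_c$ has finitely many points outside $Z$, and $\nu<\nu_j+c/2$ at all but finitely many points of $Z_j$, by Theorem \ref{siu}.

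Choose a model metric on the $\Q$-line bundle $\calo(Z)$, with curvature $c_1(Z)$. Let $\sigma$ be the logarithm of the norm of its canonical section, and put $\Phi'=\Phi-\sigma$.

In each chart, take finitely many affinoid subdomains whose relative interiors cover $V_{2,\Cp}$, and on each of which a multiple of $Z$ is principal. On such a subdomain $U$, let $g^n$ denote the corresponding equation of $nZ$, for sufficiently divisible $n$. Then
\[
\vartheta=\tfrac1n\log|g^n|-\sigma
\]
is a model function on $U$, independent of $n$, with $dd^c\vartheta=c_1(Z)$. Choose $r_1<r_0$ so that each $U$ is a union of balls of some radius larger than $r_1$, on which $\vartheta$ is constant.

By \eqref{orders}, if $n$ is large and sufficiently divisible, then every $h\in\calh_n$ is divisible by $g^n$. From now on we use only such $n$. By \eqref{Hn} and Theorem \ref{approx}, for $y\in U(\Cp)$ and $r\leq r_1$,
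\begin{equation}\label{prime}
\Phi'(y_r)=\vartheta(y)-\rho(y)+\lim_{n\to\infty}\frac1n\sup_{h\in\calh_n}\log\big|(h/g^n)(y_r)\big| .
\end{equation}

\begin{lemma}\label{slope}
Let $G$ be a finite union of affinoid subdomains of $V^\beta_{2,\Cp}\cap V^\gamma_{2,\Cp}$ which does not meet $S$. Then for all sufficiently small $r$ and all $y\in G(\Cp)$,
\[
\Phi'(y^\beta_r)\leq\Phi'(y_r^\gamma)+3c\log\Lambda .
\]
\end{lemma}

\pf {\bf Step 1:} We work in the chart $V^\gamma$, and may assume that $G$ is an affinoid contained in one of the sets $U$. Apply the maximum principle to $h/g^n$ on the balls \eqref{balls}. As in the proof of Theorem \ref{siu}, this gives $\Phi'(y_r^\beta)\leq\Phi'(y^\gamma_{\Lambda r})$.

\step2 Fix $n\geq5/c$, and choose finitely many $h_j\in\calh_n$ generating the same ideal as $\calh_n$. By \eqref{orders}, at each point of $G$ some $h_j/g^n$ vanishes to order less than $nc$. So the derivatives of these functions of order less than $nc$ have no common zero on $G$. The maximum of their absolute values is then bounded below. By \eqref{taylor} and \eqref{Hn}, there is a constant $C_1$ such that
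\[
\Phi'(y_r)\geq2c\log r-C_1\qquad\text{for all }y\in G(\Cp),\ r\leq r_1 .
\]
Also $\Phi'(y_{r_1})\leq C_2$ uniformly in $y$, since $\Phi$ is bounded above and $|g^n(y_{r_1})|$ is bounded below.

\step3 By \eqref{taylor} and \eqref{prime}, $\Phi'(y_r)$ is a convex function of $\log r$. Hence
\[
\frac{\Phi'(y_{\Lambda r})-\Phi'(y_r)}{\log\Lambda}\leq\frac{C_1+C_2+2c|\log r|}{\log(r_1/r)} .
\]
The right-hand side is at most $3c$ for small $r$.\eop

\begin{lemma}\label{local}
Let $r\leq r_1$ and $\delta>0$. For each chart, there is a model function $\phi_\alpha$ on $V^\alpha_{3,\Cp}$ such that
\[
|\phi_\alpha(y)-\Phi'(y^\alpha_r)|\leq\delta/4
\]
at all $\Cp$-points $y$, and $L-c_1(Z)+dd^c\phi_\alpha\geq\frac12H$ on $\{\tau_\alpha<-3\}$.
\end{lemma}

\pf Choose $n$ with $(5|\log r|+3)/n\leq\delta/4$. Take finitely many $h_j\in\calh_n$ generating the same ideal as $\calh_n$. They have finite order at each point. So, by \eqref{taylor} and compactness, $\max_j|h_j(y_r)|\geq\eta$ for some $\eta>0$ and all $y$.

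The restriction map from $V_2$ to $V_3$ is a uniform limit of operators of finite rank. A bounded $\calo_\Cp$-submodule of a finite-dimensional space has a finite subset which spans it with coefficients of absolute value at most $2$: take elements whose determinant is nearly maximal. So we can enlarge the finite family $(h_j)$ to make every $h\in\calh_n$ a combination $\sum c_jh_j$ with $|c_j|\leq2$, up to an error of at most $\eta$ on $V_3$. Then
\[
\sup_{h\in\calh_n}|h(y_r)|\leq2\max_j|h_j(y_r)|\qquad\text{for }y\in V_3(\Cp).
\]

Put $\phi_\alpha(y)=\frac1n\log\max_j|h_j(y_r)|-\sigma(y_r)-\rho(y)$. The required estimate follows from \eqref{Hn} and Theorem \ref{approx}. On each set $U$, formula \eqref{taylor} gives
\[
\phi_\alpha=\frac1n\log\max_{j,\nu}r^{|\nu|}\big|D^\nu(h_j/g^n)\big|+\vartheta-\rho .
\]
The maximum is bounded away from zero, and its terms tend to zero uniformly as $|\nu|\to\infty$. So only finitely many terms matter, and $\phi_\alpha$ extends to a model function. Finally, $dd^c\phi_\alpha\geq c_1(Z)-dd^c\rho\geq c_1(Z)-L+\frac12H$.\eop

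\subsection{Gluing}

\begin{theorem}\label{reg}
Some admissible blow-up of $\X_0\hat\otimes\calo_\Cp$ has projective special fibre.
\end{theorem}

\pf {\bf Step 1:} Put $\chi_\alpha=-\min(1,\max(\tau_\alpha+5,0))$ on $V^\alpha$, and $\chi_\alpha=-1$ elsewhere. These are model functions on $X$. Take $\kappa$ and $A$ from Lemma \ref{pot} (ii).

Choose a rational $\delta>0$ with $\delta A\leq\frac14$, and then $c>0$ with $3c\log\Lambda\leq\delta/4$. This determines $Z$, $S$ and $\Phi'$. Since $S$ is finite, there is a rational $s\in(3,4)$ such that none of the sets $G_\beta=\{\tau_\beta=-s\}$ meets $S$. Choose $r$ so small that Lemma \ref{slope} applies to all the sets $G_\beta\cap V_5^\gamma$. Let $\phi_\alpha$ be given by Lemma \ref{local}.

\step2 On $G_\beta\cap V^\gamma_5$ we have $\chi_\beta=-1$ and $\chi_\gamma=0$. At the $\Cp$-points of this set,
\[
\phi_\beta+\delta\chi_\beta\leq\Phi'(y_r^\beta)-\tfrac34\delta\leq\Phi'(y^\gamma_r)-\tfrac12\delta\leq\phi_\gamma+\delta\chi_\gamma-\tfrac14\delta .
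\]
By density, the inequality between the outer terms holds at all points of this set. The sets $V_5^\gamma$ cover $G_\beta$. So the index $\beta$ does not attain the maximum near $G_\beta$ in the formula
\[
\phi(x)=\delta\kappa(x)+\max_{\alpha:\ x\in V^\alpha_s}(\phi_\alpha+\delta\chi_\alpha)(x).
\]
Therefore $\phi$ is a model function on $X_\Cp$, and
\begin{equation}\label{kahler}
L-c_1(Z)+dd^c\phi\geq\tfrac12H-\delta AH\geq\tfrac14H .
\end{equation}

\step3 The class $L$ comes from a $\Q$-line bundle on the reduced special fibre of $\X_0$. Indeed, represent a multiple of each $L_i$ by a line bundle on $Y_i$. On a double curve, the two restrictions differ by a line bundle of degree zero, which is torsion because $k=\overline{\mathbb F}_p$. After taking a power, we can identify them. The cocycle conditions at the triple points then fail by elements of $k^*$, which are roots of unity. So a further power glues.

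Take an admissible blow-up on which $\phi$ and the metric on $\calo(Z)$ are defined, and let $Y'$ be its special fibre. The left-hand side of \eqref{kahler} is a $\Q$-line bundle $\mathcal L$ on $Y'_{\rm red}$. Every component of $Y'$ is the closure of the centre of a divisorial point. By \eqref{kahler}, on each component $\mathcal L$ is the sum of a nef class and the pull-back of an ample class from its image in $\X_0$.

Since $\calo(1)$ is relatively ample, $\mathcal L+t\,\calo(1)$ is ample on $Y'_{\rm red}$ for small rational $t>0$. In characteristic $p$, a multiple of it extends to $Y'$. Thus $Y'$ is projective.\eop

\subsection{Proofs of the main results}\label{end}

We return to the surface $X$ over $K$.

\medskip
\noindent{\bf Proof of Theorem \ref{main}: Step 1:} Suppose that $X$ has projective reduction. Pull back an ample line bundle from the projective special fibre to an snc model over $F$. We get a closed class of positive square. By Theorems \ref{degree} and \ref{betti}, $b_1(X)$ is even.

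\step2 Suppose that $b_1(X)$ is even, and let $\X_K$ be any model over $\calo_K$. By Theorems \ref{current} and \ref{reg}, some model of $X_\Cp$ has projective special fibre. It is dominated by an admissible blow-up of $\X_K\hat\otimes\calo_\Cp$. This blow-up is projective over it, so it also has projective special fibre.

A finitely generated open ideal contains a power of $p$, so it is defined over a finite Galois extension $K'/K$, with group $\Gamma$. Blow up the product of its conjugates. We obtain a model $\X'$ of $X_{K'}$ with an action of $\Gamma$, such that $Y'=\X'\otimes_{\calo_K}\calo_K/\mathfrak m_K$ is projective.

\step3 Each orbit of $\Gamma$ lies in an affine open subset. So the quotient $\X'/\Gamma$ exists, and it is a model of $X$ over $\calo_K$. The projective scheme $Y'/\Gamma$ maps to its special fibre by a finite universal homeomorphism. In characteristic $p$, a power of any line bundle descends along such a map \cite[Lemma 1.4]{Keel}. Hence the special fibre of $\X'/\Gamma$ is projective.\eop

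\noindent{\bf Proof of Corollary \ref{cor}: (i)} If $b_1(X)$ is odd, then $H^1(\Delta,\Z)\neq0$ by Theorem \ref{betti}. A primitive class defines a tower of connected $\Z/p^n$-covers of an snc model over $F$. Their generic fibres are connected and have $F$-points, so they are geometrically connected. This gives a non-zero Galois-invariant class in $H^1(X_\Cp,\Q_p)$. By the Hodge--Tate decomposition \cite{Sch13}, $H^1(X,\calo_X)\neq0$.

{\bf (ii)} For a smooth proper morphism $f$, the sheaves $R^1f_*\Z/\ell^n$ are locally constant \cite[Section 6.2]{Hub}. So $b_1$ is constant in the family.

{\bf (iii)} By Hartl and L\"utkebohmert \cite{HaLu}, after a finite extension the Picard variety is an extension of an abeloid variety $A$ by a torus of some dimension $t$. Moreover, the N\'eron--Severi group is finitely generated. Hence $b_1(X)=2\dim A+t$. By \cite[Theorem 1.1]{HaLi}, $t=h^{0,1}-h^{1,0}$. So the last two conditions both mean that $t=0$. They imply projective reduction by Theorem \ref{main}, and the converse is Theorem \ref{LHL}.\eop

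\section{Examples}

The degree map can be seen explicitly on a Hopf surface. Let $X=(\mathbb A^2\setminus0)/\pi^{n\Z}$, with $n\geq3$. It has an snc model whose special fibre is a cycle of $n$ copies of the blow-up of $\mathbb P^2$ at a point. A line $\Gamma_+$ in each copy is glued to the exceptional curve $\Gamma_-$ of the next one, so $\Delta$ is a circle.

Let $a$ take the value $1$ on each positively oriented edge. Then $T(a)_i=\Gamma_+-\Gamma_-$ is the class of a fibre of the ruling. It is nef and non-zero, so $\deg a>0$. The formula in the proof of Theorem \ref{betti} gives $b_1(X)=1$. We recover Li's result that $X$ has no projective reduction. The class $T(a)$ corresponds to the exact positive $(1,1)$-form on a complex Hopf surface.

For a second family of examples, let $\mathcal L$ be a line bundle on a smooth projective curve of genus $g$ over $K$. Remove the zero section from its total space, and divide by $q^\Z$, where $0<|q|<1$. The result is a bundle of Tate curves over the curve. For $g=1$ and $\deg\mathcal L\ne0$, it is a $p$-adic Kodaira surface \cite{Ueno,PZ}.

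By the Gysin sequence, the punctured total space has first Betti number $2g+1$ if $\deg\mathcal L=0$, and $2g$ otherwise. The group $q^\Z$ acts trivially on cohomology, so passing to the quotient adds one. By Theorem \ref{main}, the quotient has projective reduction exactly when $\deg\mathcal L=0$.

\end{document}
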